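\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\S{\mathbb S}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\CP{\mathbb{CP}}
\def\U{\mathrm U}
\def\fu{\mathfrak u}
\def\cA{\mathcal A}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cG{\mathcal G}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Compactness of conformal structures]{Compactness of the conformal structures of superconformal minimal surfaces in $\S^4$ and $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the closed minimal immersions into $\S^4$ or $\CP^2$ which are not superminimal, and have genus $g$ and area at most $\Lambda$, induce conformal structures in a compact subset of the moduli space. In particular this holds for all immersed minimal surfaces in $\S^3$ and for all links of special Lagrangian cones in $\C^3$. Neither embeddedness nor smallness of $\Lambda$ is assumed. The proof compares two facts about the flat connections underlying the affine Toda system. Under area and genus bounds, their holonomy around a sufficiently long neck is exactly trivial, in any codimension. For a superconformal immersion, their holonomy is generically faithful.
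\end{abstract}
\maketitle

\section{Introduction}

A sequence of closed minimal surfaces with bounded area and genus can lose compactness in two ways: it can blow up at points, or its conformal structures can degenerate. The first phenomenon has been analyzed in detail since the work of Sacks-Uhlenbeck \cite{SU}, see Parker \cite{Pa}. The second has been ruled out only in special situations. Choi-Schoen \cite{CS} proved smooth compactness for minimal surfaces of fixed genus in $\S^3$, by a method which needs embeddedness and codimension one. In any codimension, Kuwert-Li \cite{KL} and Rivi\`ere \cite{Ri} bounded the conformal structure when the Willmore energy, which for a minimal surface in $\S^n$ is the area, stays below a threshold of at most $8\pi$. For an arbitrary area bound, Chen-Tian \cite{CT}, Zhu \cite{Zh} and Chen-Li \cite{CL} described the nodal limit of a degenerating sequence. These descriptions leave open whether such a sequence exists.

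Let $\Sigma$ be a closed connected Riemann surface. A conformal minimal immersion $f:\Sigma\to\S^4$ carries the holomorphic differential $Q=\langle f_{zz},f_{zz}\rangle dz^4$. We call $f$ \emph{superminimal} if $Q\equiv0$, and \emph{superconformal} otherwise. Away from the zeros of $Q$, the structure equations of $f$ form the affine Toda system \cite{FPPS}
\begin{equation}\label{toda}
-\Delta u^1=e^{u^1}-e^{u^3},\qquad -\Delta u^2=e^{u^2}-e^{u^3},\qquad u^1+u^2+2u^3=0 .
\end{equation}
Surfaces in $\S^3$ correspond to the sinh-Gordon equation, $u^1=u^2$. In $\CP^2$ we use the same terminology, $Q$ being a cubic differential (see Section \ref{sec:cp2}), and one obtains the affine Toda system which contains the Tzitz\'eica equation \cite{BPW}.

The blow-up analysis of \eqref{toda} is due to Liu-Wang \cite{LW}. It extends the result of Jost-Wang-Ye-Zhou \cite{JWYZ} for the sinh-Gordon equation, and was continued in \cite{CWYZ,CNY}. This theory takes place on a fixed domain. Our main result says that for closed surfaces the domain cannot degenerate. Let $\mathcal M_g$ be the moduli space of closed Riemann surfaces of genus $g$.

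\begin{thm}\label{thm:main}
For every $g\ge1$ and $\Lambda>0$ there is a compact subset of $\mathcal M_g$ which contains every Riemann surface of genus $g$ admitting a superconformal minimal immersion into $\S^4$ or $\CP^2$ of area at most $\Lambda$.

In particular, the same holds for all conformal minimal immersions into $\S^3$, all minimal Lagrangian ones into $\CP^2$, and all minimal Legendrian ones into $\S^5$.
\end{thm}

We are not aware of an earlier proof even for immersed surfaces of genus two in $\S^3$. None of the hypotheses can be dropped. Unbranched covers of the Clifford torus show that the area bound is needed. Double covers of it with two colliding branch points show that $f$ must be an immersion. Finally, by Bryant \cite{Br} every closed Riemann surface has a superminimal immersion into $\S^4$, the projection of an algebraic curve in $\CP^3$ whose degree determines the area. The Riemann surfaces occurring in a given degree form a constructible set, so for some degree they are dense in $\mathcal M_g$.

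By Theorem \ref{thm:main}, a sequence of such surfaces subconverges to a bubble tree over a \emph{smooth} surface of genus $g$, so that only blow-up at points remains. We do not claim smooth compactness: spherical bubbles, and a branched or constant principal map, are not excluded.

The theorem follows from two results of independent interest. For a map $\varphi:\Sigma\to\U(n)$, split $A=\varphi^{-1}d\varphi=A'+A''$ into types and put
\begin{equation}\label{alpha}
\alpha_\lambda=\tfrac12(1-\lambda^{-1})A'+\tfrac12(1-\lambda)A'',\qquad\lambda\in\C^* .
\end{equation}
Then $\varphi$ is harmonic if and only if all connections $d+\alpha_\lambda$ are flat \cite{Uh}. Maps into spheres and projective spaces are regarded as maps into $\U(n)$ by the Cartan immersion.

\begin{thm}\label{thm:neck}
For all $g,n,\Lambda$ there is $M_0$ with the following property. Let $\Sigma$ have genus $g$, and let $\varphi:\Sigma\to\U(n)$ be weakly conformal and harmonic with energy at most $\Lambda$. Then on every embedded annulus in $\Sigma$ of modulus at least $M_0$, the holonomy of $d+\alpha_\lambda$ is trivial for all $\lambda\in\C^*$.
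\end{thm}

\begin{thm}\label{thm:faithful}
For a superconformal minimal immersion of $\Sigma$ into $\S^4$ or $\CP^2$, the holonomy representation of $\pi_1(\Sigma)$ defined by $d+\alpha_\lambda$ is faithful for all but countably many $\lambda$.
\end{thm}

Theorem \ref{thm:neck} alone has the following consequence in every codimension.

\begin{cor}\label{cor:flux}
Consider a sequence of closed branched minimal surfaces in $\S^n$ with bounded area and genus. If a conformal minimal immersion $\psi$ of a punctured disc into $\R^n$ is a smooth local limit of their dilations, with factors tending to infinity, then $\oint*d\psi=0$ and $\oint\psi\wedge*d\psi=0$ around the puncture. In particular neither the catenoid nor the complex curve $\{zw=1\}$ can bubble off.
\end{cor}

Let us describe the ideas. The Pohozaev identity, which is the main tool in \cite{LW}, cannot exclude a neck, since pieces of minimal surfaces with arbitrarily thin necks do exist. We use a different mechanism. On a neck $\{xy=t\}$ put $L=-\log|t|$. We show that the energy of the harmonic map with given boundary values is a real analytic function of $t$, $Lt$ and $1/L$. Its derivative with respect to $L$ alone is
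\[
-2\int_0^{2\pi}\frac{\tr R(e^{i\vartheta})^2}{\sin^2\vartheta}\,d\vartheta ,
\]
where $R$ is Hermitian and $e^{2\pi iR(\lambda)}$ is the monodromy around the neck. One minimal surface is critical only under simultaneous variations of $t$ and $L$. But the logarithm is not subanalytic, and this forces a degenerating \emph{sequence} to be critical in each variable separately. Hence $R=0$. For Theorem \ref{thm:faithful} we let $\lambda\to0$ and follow a geodesic of the flat metric defined by $Q$. The point is that no cancellation occurs at a zero of $Q$, whatever its order, as long as $f$ is unbranched there.

Several ingredients have precedents. We describe necks by the loop group method of Dorfmeister-Pedit-Wu \cite{DPW}, in which a dependence on $t$ and $t\log t$ appears in Traizet's gluing construction \cite{Tr}. Lemma \ref{lem:pairing} is an analogue of Goldman's formula for twist flows \cite{Go}. For surfaces of higher genus in $\S^3$, Heller \cite{He} proved that the holonomy is generically non-abelian. Matching dominant directions along saddle connections is the strategy of Loftin-Tamburelli-Wolf \cite{LTW} for Hitchin representations, see also \cite{Ma}. The use of the rotational symmetry at a turning point goes back to Sibuya \cite{Si}.

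Section \ref{sec:basic} contains four basic lemmas. In Section \ref{sec:local} we study a single neck, and in Section \ref{sec:global} we prove Theorem \ref{thm:neck} and Corollary \ref{cor:flux}. Theorems \ref{thm:faithful} and \ref{thm:main} are proved for $\S^4$ in Section \ref{sec:main} and for $\CP^2$ in Section \ref{sec:cp2}. The Appendix states three classical results that we use.

\section{Some basic lemmas}\label{sec:basic}

We use the metric $\langle X,Y\rangle=-\tr XY$ on $\fu=\fu(n)$, and $E(\varphi)=\frac12\int|d\varphi|^2$. A map $f$ into $\S^{n-1}$ or $\CP^{n-1}$ determines a line bundle $V_0\subset\Sigma\times\C^n$. Let $\varphi$ be $1$ on $V_0$ and $-1$ on $V_0^\perp$. This is the composition of $f$ with the Cartan immersion, which is totally geodesic and homothetic. Hence $\varphi$ is conformal and harmonic if $f$ is, and $E(\varphi)$ is then a fixed multiple of the area of $f$. Moreover $-\frac12A$ is the off-diagonal part of $d$ with respect to $V_0\oplus V_0^\perp$.

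For $0<|t|<1$ let
\[
\cA_t=\{(x,y)\in\C^2:\ xy=t,\ |x|\le1,\ |y|\le1\},\qquad C_+=\{|x|=1\},\quad C_-=\{|y|=1\}.
\]
We first put the known compactness theory into the form we need.

\begin{lem}\label{lem:tree}
Let $\varphi_k:\Sigma_k\to\U(n)$ be weakly conformal harmonic maps of fixed genus and bounded energy. There are a closed, possibly disconnected, surface $\hat S$, a finite dimensional real analytic family of complex structures $J_\mu$ on it, and disjoint discs $\{|x_j|\le2\}$, $\{|y_j|\le2\}$, $1\le j\le r$, with coordinates holomorphic for all $J_\mu$, such that the following holds along a subsequence. Let $S$ be $\hat S$ without the open unit discs.
\begin{enumerate}
\item $\Sigma_k$ is obtained from $(S,J_{\mu_k})$ by attaching necks $\cA_{t_{jk}}$ with coordinates $(x_j,y_j)$, where $\mu_k\to0$ and $t_{jk}\to0$.
\item Away from the centers of the discs, $\varphi_k$ converges smoothly to a harmonic map $\varphi_\infty$ on $\hat S$.
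\item The oscillation of $\varphi_k$ on $\{|x_j|,|y_j|\le\delta\}$ tends to $0$ as $k\to\infty$ and then $\delta\to0$.
\item Embedded annuli in $\Sigma_k$ whose moduli tend to infinity are eventually null-homotopic or homotopic to a neck.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Pa,CT,Zh} a subsequence converges to a harmonic map on a nodal surface with finitely many bubbles, and all necks shrink to points because the Hopf differentials vanish. Add a fixed number of marked points to $\Sigma_k$ so that every limit component, including every bubble, is stable. The marked surfaces then converge to this nodal surface in the sense of Deligne-Mumford. Let $\hat S$ be its normalization. The plumbing family in (1) is its universal unfolding \cite{RS}, which gives (1)--(3). An annulus as in (4) contains a subannulus of large modulus without marked points. Its core is trivial, peripheral, or homotopic to a short geodesic of the punctured surface, and the short geodesics are the cores of the necks.
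\end{proof}

The next lemma separates $t$ from $\log|t|$.

\begin{lem}\label{lem:log}
Let $\mathcal F(w,t,\tau,\ell)$ be real analytic near $0\in\R^d\times\C^r\times\C^r\times\R^r$, and put
\[
\cG(w,t,L)=\mathcal F\big(w,t,(L_jt_j)_j,(1/L_j)_j\big),\qquad s_j=L_j+\log|t_j|,\qquad H_j=-\partial\cG/\partial L_j .
\]
Let $z_k$ be points with $w\to0$, $0\ne t_j\to0$ and $s_j=0$ for all $j$. Suppose that at each $z_k$
\begin{equation}\label{crit}
d\cG=-\sum_jH_j\,ds_j,\qquad H_j\ge0\ \text{ for all } j.
\end{equation}
Then $H_j(z_k)=0$ for all $j$ and all large $k$.
\end{lem}

\begin{proof}
Otherwise $\sum_jH_j(z_k)>0$ along a subsequence. Restrict $\mathcal F$ to a small box, and $\cG$ to the corresponding open set, with $t_j\neq0$ and $L_j>0$. Then $\cG$ is definable in $\R_{\rm an}$, and its restriction to $\{s_1=\dots=s_r=0\}$ is definable in $\R_{\rm an,exp}$. By Sard's theorem and Theorem \ref{thm:omin}, this restriction has finitely many critical values. The $z_k$ are critical points of it, so we may assume $\cG(z_k)=c$ for all $k$.

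Let $Z$ be the set of all points where $\cG=c$, \eqref{crit} holds and $\sum_jH_j>0$. We do not require $s_j=0$. The forms $ds_j$ have rational coefficients, so $Z$ is definable in $\R_{\rm an}$. In the coordinates $(w,t,\ell)$, $\ell_j=1/L_j$, the origin lies in its closure. By Theorem \ref{thm:omin} there is a real analytic curve $(w,t,\ell)(\sigma)$ which starts at the origin and lies in $Z$ for small $\sigma>0$. Along it $L_j=c_j\sigma^{-n_j}(1+O(\sigma))$ with $c_j>0$ and $n_j\ge1$, while $\frac{d}{d\sigma}\log|t_j|=O(1/\sigma)$. Hence $ds_j/d\sigma<0$ for all $j$ and small $\sigma$. Now \eqref{crit} gives $d\cG/d\sigma>0$, which contradicts $\cG=c$.
\end{proof}

Let $W=H^1(\S^1,\mathfrak{gl}_n\C)$ be the Banach algebra of loops $X=\sum X_p\lambda^p$. Let $W_+$ consist of the loops without negative powers, and $W_u$ of the $\fu$-valued loops with $X(1)=0$. Then $W=W_u\oplus W_+$, and the projection to $W_u$ is
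\begin{equation}\label{proj}
X_u=\sum_{p<0}\big(X_p(\lambda^p-1)-X_p^*(\lambda^{-p}-1)\big).
\end{equation}

\begin{lem}\label{lem:iwasawa}
Every $\Psi\in W$ near $1$ factors uniquely as $\Psi=FB$, with $F\in\exp W_u$ and $B\in\exp W_+$ near $1$. The factors are real analytic in $\Psi$, and
\begin{equation}\label{dF}
F^{-1}\delta F=(B\Psi^{-1}\delta\Psi B^{-1})_u .
\end{equation}
The same holds in the Banach algebra $H^{3/2}(\S^1,W)$.
\end{lem}

\begin{proof}
Apply the inverse function theorem to $(X,Y)\mapsto e^Xe^Y$ on $W_u\oplus W_+$, and note that $B\Psi^{-1}\delta\Psi B^{-1}=F^{-1}\delta F+\delta B\,B^{-1}$.
\end{proof}

We write $\Pi(\Psi)=F(-1)\in\U(n)$.

Now let $\varphi$ be harmonic on a cylinder with conformal coordinate $s+i\theta$, $\theta\in\R/2\pi\mathbb Z$. We identify a variation with $Y=\varphi^{-1}\delta\varphi$, so that $\delta A=dY+[A,Y]$. On a circle $s={\rm const}$ put
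\[
\omega(X,Y)=\int\big(\langle\partial_sX,Y\rangle-\langle X,\partial_sY+[A_s,Y]\rangle\big)\,d\theta .
\]
This equals $\int(\langle\nabla_sX,Y\rangle-\langle X,\nabla_sY\rangle)d\theta$ for the Levi-Civita connection $\nabla=d+\frac12[A,\cdot]$. So it is independent of $s$ when $X$ and $Y$ are Jacobi fields.

\begin{lem}\label{lem:pairing}
Let $\delta$ be the derivative along a smooth family of harmonic maps of the cylinder, let $Y=\varphi^{-1}\delta\varphi$, and fix $\lambda=e^{i\vartheta}\ne\pm1$. Suppose that $\tilde F$ is unitary, $R$ is a Hermitian matrix, both depend smoothly on the parameter, and
\[
\tilde F^{-1}d\tilde F=\alpha_\lambda,\qquad\tilde F(s,\theta+2\pi)=e^{2\pi iR}\tilde F(s,\theta).
\]
Then $K=\tilde F^{-1}R\tilde F$ satisfies $\omega(iK,Y)=2\pi\,\delta(\tr R^2)/\sin\vartheta$.
\end{lem}

\begin{proof}
Put $c=\frac12(1-\cos\vartheta)$ and $\sigma=\frac12\sin\vartheta$, so that $c(c-1)=-\sigma^2$. The components of $\alpha=\alpha_\lambda$ are $\alpha_s=cA_s+\sigma A_\theta$ and $\alpha_\theta=cA_\theta-\sigma A_s$. The field $V=iK$ is single valued and $dV=-[\alpha,V]$. Integrating by parts in $\theta$,
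\begin{align*}
\int\langle V,\delta\alpha_\theta\rangle
&=\int\Big(-c\langle\partial_\theta V+[A_\theta,V],Y\rangle-\sigma\langle V,\delta A_s\rangle\Big)\\
&=\sigma\int\Big(-\langle[cA_s+\sigma A_\theta,V],Y\rangle-\langle V,\delta A_s\rangle\Big)=\sigma\,\omega(V,Y).
\end{align*}
On the other hand $\langle V,\delta\alpha_\theta\rangle=\partial_\theta\langle iR,\delta\tilde F\tilde F^{-1}\rangle$. Since $e^{2\pi iR}$ commutes with $R$, the integral of this is $\langle iR,\delta(e^{2\pi iR})e^{-2\pi iR}\rangle=2\pi\tr(R\,\delta R)$.
\end{proof}

\section{Local behavior on a neck}\label{sec:local}

On $\cA_t$ we write $x=e^{s+i\theta}$, so the outer normal derivative on $C_\pm$ is $\partial_\nu=\pm\partial_s$. We parametrize $C_+$ by $x$ and $C_-$ by $y$, and take boundary values in $\mathcal B=H^{3/2}(\S^1,\U(n))^2$. A parameter $p=(t,\tau,\ell)\in\C\times\C\times\R$ is called \emph{geometric} if $t\ne0$, $\tau=Lt$ and $\ell=1/L$ with $L=-\log|t|$.

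\begin{thm}\label{thm:local}
Let $r_0>0$. Near $(b,p)=(1,0)$ there are real analytic maps
\[
\cN(b,p)\in H^{1/2}(\S^1,\fu)^2,\qquad e(b,p)\in\R,
\]
with $D_b\cN(1,0)=|\partial_\theta|\oplus|\partial_\theta|$, such that the following holds for geometric $p$.
\begin{enumerate}
\item There is a harmonic map $\varphi\in H^2(\cA_t)$ with image in $B_{r_0}(1)$ and boundary values $b$, for which $\varphi^{-1}\partial_\nu\varphi=\cN(b,p)$ and $E(\varphi)=e(b,p)$. It depends smoothly on $(b,t)$, if nearby necks are identified by diffeomorphisms preserving $x$ near $C_+$ and $y$ near $C_-$.
\item The number
\[
H=-\frac{\partial}{\partial L}\Big|_{L=-\log|t|}e(b,t,Lt,1/L)
\]
is nonnegative. If $H=0$, then all $d+\alpha_\lambda$ have trivial holonomy on $\cA_t$.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Step 1:} Holomorphic data.

Let $\cO$ be the Hilbert space of series $P=P^0+\sum_{j\ge1}(P^jx^j+P^{-j}y^j)$ with $P^j\in W$ and $\sum(1+|j|)^3\|P^j\|^2<\infty$. Define $\cO'$ in the same way with the weight $1+|j|$. We multiply series using $xy=t$. For $|t|\le1$ the coefficients of a product are dominated by the convolution of the norms of the coefficients. Hence the products $\cO\times\cO\to\cO$ and $\cO\times\cO'\to\cO'$ are uniformly bounded, as they are for $H^{3/2}$ and $H^{1/2}$, and they are holomorphic in $t$ for $|t|<1$. The same is true for the restrictions to $C_\pm$. The operator $D=x\partial_x-y\partial_y:\cO\to\cO'$ multiplies $P^j$ by $j$.

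Let $\pi_-$ be the projection onto the powers $\lambda^p$ with $p\le-2$. For $\rho\in\pi_-W$ put $h=\rho+\rho^*$ and
\[
\mathcal R\rho=h-\tfrac12(1+\cos\vartheta)h(1)-\tfrac12(1-\cos\vartheta)h(-1),\qquad\lambda=e^{i\vartheta}.
\]
Let $a\in\fu$. Let $\eta\in\cO$ be independent of $\lambda$ and let $\tilde P\in\pi_-\cO$, with $\eta^0=\tilde P^0=0$. Put
\[
R=(\lambda-\lambda^{-1})a+\mathcal R\rho,\qquad P=1+\lambda^{-1}\eta+\tilde P,\qquad\xi=P^{-1}(DP+RP)\in\cO'.
\]
Then $R$ is Hermitian on the circle, $R(\pm1)=0$ and $\pi_-R=\rho$. We solve
\begin{equation}\label{horizontal}
\pi_-\xi=0
\end{equation}
for $(\tilde P,\rho)$. At the origin, the derivative of $\pi_-\xi$ in $(\tilde P,\rho)$ is $D\tilde P+\rho$, an isomorphism onto $\pi_-\cO'$, and its derivative in $(\eta,a)$ is zero. So $(\tilde P,\rho)$ is a real analytic function of $(\eta,a,t)$. It vanishes when $(\eta,a)=0$, and its derivative at the origin is zero.

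For $t=0$ the map $P\mapsto P^0$ is multiplicative. Then $\xi^0=R$, and \eqref{horizontal} gives $\rho=0$. Consequently, with $t=t_1+it_2$,
\begin{equation}\label{division}
\rho=t_1\rho_1+t_2\rho_2,\qquad\rho_i=\int_0^1(\partial_{t_i}\rho)(\eta,a,\sigma t)\,d\sigma,
\end{equation}
and the $\rho_i$ are real analytic.

Now let $q=(g,v,\eta)$ be near $(1,0,0)$, with $g\in\U(n)$ and $v\in\fu$, and let $p$ be near $0$. Put
\[
a=\ell v,\qquad T=(\lambda-\lambda^{-1})v+\mathcal R(\tau_1\rho_1+\tau_2\rho_2).
\]
The loop $T$ is small and real analytic in $(q,p)$. By \eqref{division},
\begin{equation}\label{TLR}
T=LR\qquad\text{whenever }p=(t,Lt,1/L),
\end{equation}
whether or not $L=-\log|t|$.

\medskip\noindent\textbf{Step 2:} The harmonic maps.

Let $p$ be geometric. On $\cA_t$ we have $|x|^R=e^{-\sigma T}$ with $0\le\sigma\le1$. So $|x|^RP$ is uniformly close to $1$, and we can factor $|x|^RP=FB$. Define
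\[
\varphi=g\,\Pi(|x|^RP).
\]
This map has small image. Like $P$, it lies in $H^2(\cA_t)$ and depends smoothly on $(q,t)$ in the sense of (1).

The unitary loop $\tilde F=e^{i\theta R}F$ satisfies $\tilde F(1)=1$, $g\tilde F(-1)=\varphi$ and $\tilde FB=x^RP$. As in \eqref{dF},
\[
\tilde F^{-1}d\tilde F=(B\xi B^{-1}\,dx/x)_u .
\]
By \eqref{horizontal}, the only negative power in $B\xi B^{-1}$ is $\lambda^{-1}$. By \eqref{proj} the right side therefore has the form \eqref{alpha}, and evaluation at $\lambda=-1$ shows that it is the form $\alpha_\lambda$ of $\varphi$. Thus $\varphi$ is harmonic, and $\tilde F$ has monodromy $e^{2\pi iR}$. If $R=0$, the holonomy is trivial for $|\lambda|=1$, and by analyticity for all $\lambda$.

\medskip\noindent\textbf{Step 3:} The Dirichlet problem.

For arbitrary small $p$, factor $P|_{C_+}=F_+B_+$ and $e^{-T}P|_{C_-}=F_-B_-$, and put
\[
b_\pm=gF_\pm(-1),\qquad\cN_\pm=\pm(B_\pm\xi B_\pm^{-1})_u(-1).
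\]
These are real analytic in $(q,p)$, with values in $H^{3/2}$ and $H^{1/2}$. For geometric $p$ they are the Dirichlet and Neumann data of $\varphi$. Write $\eta=\eta_+(x)+\eta_-(y)$. At $q=(1,0,0)$, $p=0$, formula \eqref{proj} gives
\[
\delta b_+=\delta g-2(\delta\eta_+-\delta\eta_+^*),\qquad
\delta b_-=\delta g-4\delta v-2(\delta\eta_--\delta\eta_-^*),\qquad
\delta\cN_\pm=|\partial_\theta|\,\delta b_\pm .
\]
Hence $\delta q\mapsto\delta b$ is an isomorphism, and $q$ is a real analytic function of $(b,p)$. This defines $\cN(b,p)$. For $b=1$ we have $q=(1,0,0)$, so $R=0$ and $\varphi$ is constant. For $b=\exp\beta$ put
\begin{equation}\label{energy}
e(b,p)=\int_0^1\int_{C_+\cup C_-}\langle\cN(\exp(\sigma\beta),p),\beta\rangle\,d\theta\,d\sigma .
\end{equation}
This function is real analytic. For geometric $p$ it equals $E(\varphi)$, by the first variation formula. This proves (1).

\medskip\noindent\textbf{Step 4:} We claim that
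\begin{equation}\label{H}
H=2\int_0^{2\pi}\frac{\tr R(e^{i\vartheta})^2}{\sin^2\vartheta}\,d\vartheta .
\end{equation}
By Step 2 this implies (2). By Hardy's inequality, the right side is a bounded quadratic form on the loops in $W$ which vanish at $\pm1$.

Fix $t$ and $b$, put $L_0=-\log|t|$, and let $L$ vary near $L_0$. Then $(g,a,\eta)$ varies with $L$. By \eqref{TLR}, $(b_+,\cN_+)$ are the data on $C_+$ of $g\Pi(|x|^RP)$, and $(b_-,\cN_-)$ are the data on $C_-$ of $g\Pi(e^{-(L-L_0)R}|x|^RP)$. The first maps are harmonic on $\cA_t$, so their variation at $L_0$ is a Jacobi field $Z$. By \eqref{dF} the variation of the second maps is $Z+X$, where
\[
X=-K_u(-1),\qquad K=F^{-1}RF=\tilde F^{-1}R\tilde F .
\]
The loop $K$ is Hermitian and vanishes at $\pm1$. Hence
\[
X=-2\sum_{p\text{ odd}}\operatorname{sgn}(p)K_p=\frac1\pi\int_0^{2\pi}\frac{iK(e^{i\vartheta})}{\sin\vartheta}\,d\vartheta .
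\]
The last equality holds for trigonometric polynomials vanishing at $\pm1$, because for $p>0$ the integral $\int_0^{2\pi}\frac{\sin p\vartheta}{\sin\vartheta}d\vartheta$ is $2\pi$ if $p$ is odd and $0$ if $p$ is even. It extends by density.

Let $Y$ be the Jacobi field induced by a variation $\delta b$ at $L=L_0$. Since $b$ does not depend on $L$, we have $Z=0$ on $C_+$ and $Z+X=0$ on $C_-$. Therefore
\[
\int_{C_+\cup C_-}\langle\partial_L\cN,Y\rangle\,d\theta=\omega_{C_+}(Z,Y)-\omega_{C_-}(Z+X,Y)=-\omega_{C_-}(X,Y).
\]
By Lemma \ref{lem:pairing}, on every interior circle
\[
\omega(X,Y)=2\,\delta\int_0^{2\pi}\frac{\tr R^2}{\sin^2\vartheta}\,d\vartheta ,
\]
and this extends to $C_-$ since $X,Y\in H^2$. Insert this in the $L$-derivative of \eqref{energy}. As $R=0$ for $b=1$, we obtain \eqref{H}.
\end{proof}

As a check, $\eta=0$ gives the geodesic $\varphi=g\exp(4sa)$, with energy $16\pi|v|^2/L$. Both sides of \eqref{H} then equal $16\pi|a|^2$.

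\section{Holonomy around the necks}\label{sec:global}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
If the theorem fails, there is a sequence as in Lemma \ref{lem:tree} such that, for every $k$, some $d+\alpha_\lambda$ has nontrivial holonomy around some neck. Let $g_j$ be the common value of $\varphi_\infty$ at $x_j=0$ and $y_j=0$. For a map $u$ on $S$, let $b_j(u)\in\mathcal B$ be the restriction of $g_j^{-1}u$ to the $j$-th pair of boundary circles.

Take $r_0$ from Theorem \ref{thm:JK}. After dilating the coordinates $x_j,y_j$ by a large fixed factor, $b_j(\varphi_\infty)$ is as close to $1$ as we wish, and $\varphi_k$ maps the $j$-th neck into $B_{r_0}(g_j)$ for large $k$. By Theorem \ref{thm:JK}, $g_j^{-1}\varphi_k$ coincides on this neck with the map of Theorem \ref{thm:local}.

\medskip\noindent\textbf{Step 1:} Reduction to finite dimensions.

For $u\in H^2(S,\U(n))$ near $\varphi_\infty$ and small $\mu$, $p=(p_1,\dots,p_r)$, put
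\[
\mathcal E(u,\mu,p)=E(u;J_\mu)+\sum_je(b_j(u),p_j),
\]
\[
\mathcal T(u,\mu,p)=\Big(d*_\mu(u^{-1}du),\ \big(u^{-1}\partial_\nu u+\cN(b_j(u),p_j)\big)_j\Big)\in L^2\times H^{1/2},
\]
where $\nu$ is now the outer normal of $S$. Both maps are real analytic. If $p_k$ is the geometric parameter belonging to $(t_{jk})_j$, then $\mathcal T(\varphi_k,\mu_k,p_k)=0$ and $(\varphi_k,\mu_k,p_k)\to(\varphi_\infty,0,0)$.

Let $\mathcal T'=D_u\mathcal T(\varphi_\infty,0,0)$. Up to lower order terms, it sends $Y$ to $(\Delta Y,\partial_\nu Y+D_b\cN\,Y)$. On a flat half cylinder, Fourier series give
\[
\|Y\|_{H^2}+\|Y|_\partial\|_{H^{3/2}}\le C_0\big(\|\Delta Y\|_{L^2}+\|\partial_\nu Y+|\partial_\theta|Y\|_{H^{1/2}}+\|Y\|_{L^2}\big)
\]
with a universal constant $C_0$. We may assume that $D_b\cN(b_j(\varphi_\infty),0)$ differs from $|\partial_\theta|\oplus|\partial_\theta|$ by less than $1/(4C_0)$ in operator norm. Cutting off in the collars $1\le|x_j|\le2$, $1\le|y_j|\le2$ and using interior estimates, we obtain
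\[
\|Y\|_{H^2(S)}\le C\big(\|\mathcal T'Y\|+\|Y\|_{H^1(S)}\big).
\]
So $\mathcal T'$ has finite dimensional kernel and closed range. Compose $\mathcal T$ with the orthogonal projection onto this range and apply the implicit function theorem. All zeros of $\mathcal T$ near $(\varphi_\infty,0,0)$ then lie in a real analytic family $u=u(w,\mu,p)$, $w\in\ker\mathcal T'$. In particular $\varphi_k|_S=u(w_k,\mu_k,p_k)$ with $w_k\to0$.

\medskip\noindent\textbf{Step 2:} The differential of the energy.

Substitute $p_j=(t_j,L_jt_j,1/L_j)$ in $\mathcal E$. On the set where all $s_j=L_j+\log|t_j|$ vanish, $\mathcal E$ is the energy of a continuous, piecewise $H^2$ map on a closed Riemann surface. Both the map and the conformal structure depend smoothly on $(u,\mu,t)$. A weakly conformal harmonic map is critical under variations of the map and of the conformal structure. So at $\varphi_k$ the differential $d\mathcal E$ is a linear combination of the $ds_j$. Comparing the coefficients of $dL_j$ gives
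\[
d\mathcal E=-\sum_jH_{jk}\,ds_j ,
\]
where $H_{jk}\ge0$ is the number in Theorem \ref{thm:local}(2) for the $j$-th neck of $\varphi_k$.

This identity persists when we substitute $u=u(w,\mu,p)$. Thus Lemma \ref{lem:log} applies to $\mathcal F=\mathcal E(u(w,\mu,p),\mu,p)$, with $(w,\mu)$ in the role of $w$. It gives $H_{jk}=0$ for all $j$ and large $k$. Hence the holonomy around every neck is trivial, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flux}]
Choose in the punctured disc a round annulus of modulus $2M_0$. For large $k$ it corresponds to an annulus of modulus at least $M_0$ in the $k$-th surface $f_k$, and there the holonomy is trivial. Differentiating it at $\lambda=1$ gives $\oint*A=0$. Since $A=2(f_k\,df_k^T-df_k\,f_k^T)$, this says $\oint f_k\wedge*df_k=0$. After a rotation we can write $f_k=(\sqrt{1-\epsilon_k^2|\psi_k|^2},\epsilon_k\psi_k)$ with $\epsilon_k\to0$ and $\psi_k\to\psi$. Divide the components of $\oint f_k\wedge*df_k$ which involve the first coordinate by $\epsilon_k$, divide the others by $\epsilon_k^2$, and pass to the limit. This gives both identities. The catenoid violates the first. For $w=1/z$ we have $\oint(z*dw-w*dz)=-4\pi$, which violates the second.
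\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $f:\Sigma\to\S^4$ be a superconformal minimal immersion. Put $N=4$; the next section uses the same arguments with $N=3$. Split
\[
\Sigma\times\C^5=V_0\oplus V_1\oplus V_2\oplus V_3=\C f\oplus T^{1,0}\oplus(V_+\oplus V_-)\oplus T^{0,1},
\]
where $V_\pm$ are the isotropic lines of the complexified normal bundle. The structure equations say that
\begin{equation}\label{cyclic}
d=\nabla+\Phi-\Phi^* .
\end{equation}
Here $\nabla$ is a unitary connection preserving each line bundle, and $\Phi$ is a $\nabla$-holomorphic $(1,0)$-form mapping $V_i$ to $V_{i+1}$, $i\in\mathbb Z/N$. In $d+\alpha_\lambda$ the two components of $\Phi$ which enter or leave $V_0$ are multiplied by $\lambda^{-1}$, and their adjoints by $\lambda$. Rescaling the $V_i$ by constants, we see that $d+\alpha_\lambda$ is gauge equivalent to
\[
\nabla^\zeta=\nabla+\zeta^{-1}\Phi-\zeta\Phi^*,\qquad\zeta^N=\lambda^2 .
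\]

Near any point choose a coordinate with $Q=z^mdz^N$, $m\ge0$, and put
\[
M=m+N,\qquad h=M/N .
\]
Since $f$ is an immersion, we can take the holomorphic frame $e_0=f$, $e_1=f_z$, $e_\pm\in V_\pm$, $e_3\in V_3$, normalized by $\langle e_+,e_-\rangle=1$ and $\langle e_1,e_3\rangle=-1$ for the complex bilinear product. As $\Phi=\Phi(z)dz$ is skew for this product, it acts by
\[
e_0\mapsto e_1,\qquad e_1\mapsto a_+e_++a_-e_-,\qquad e_\pm\mapsto a_\mp e_3,\qquad e_3\mapsto e_0,
\]
with $2a_+a_-=z^m$. After rescaling $e_\pm$ we have $a_\pm=z^{m_\pm}/\sqrt2$. This normal form has the following properties.
\begin{itemize}
\item[(a)] Each nonzero entry $\Phi_{ij}(z)$ is a multiple of a power $z^{m_{ij}}$. The eigenvalues of $\Phi(1)$ are simple. They are the $N$-th roots of unity and possibly $0$.
\item[(b)] There is a real diagonal matrix $\Theta$ with $\Theta_i-\Theta_j=m_{ij}+1-h$ for these entries. Thus $\Phi(z)=z^{h-1}z^\Theta\Phi(1)z^{-\Theta}$.
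\item[(c)] There are integers $k_i$ with $k_i-k_j\equiv m_{ij}+1\pmod M$ for these entries.
\end{itemize}
Explicitly, $(k_0,k_1,k_+,k_-,k_3)=(0,1,l,-l,-1)$, where $l=m_++2$ satisfies $2\le l\le M-2$.

Fix $\beta\in\R$ and consider on $\C$ the model equation
\begin{equation}\label{model}
dy/dz=e^{i\beta}\Phi(z)y .
\end{equation}
With $w=e^{i\beta}z^h/h$ and $\tilde y=z^{-\Theta}y$ it becomes $d\tilde y/dw=(\Phi(1)-\Theta/(hw))\tilde y$, so Theorem \ref{thm:wasow} applies. The \emph{exponent} of a solution along a ray from $0$ is $\limsup|w|^{-1}\log|y|$. We call the ray \emph{generic} if the numbers $\operatorname{Re}(\nu e^{i\arg w})$, for $\nu$ an eigenvalue of $\Phi(1)$, are distinct. These numbers are then the possible exponents. Angles between rays are measured by $\arg w$, so the total angle is $2\pi h$.

\begin{lem}\label{lem:stokes}
Consider two generic rays such that both angles between them are at least $\pi$. If a nonzero solution of \eqref{model} has the smallest possible exponent along the first ray, then it has the largest possible exponent along the second.
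\end{lem}

\begin{proof}
\textbf{Step 1:} Reduction to a trigonometric sum. This step uses only (a)--(c).

In the sector $|\arg w-\pi|<\pi/N$ the eigenvalue $1$ gives the strictly smallest exponent. So there is a solution $y_0$, unique up to scale, which has the smallest exponent on all rays of this sector. Every ray with $0\le\arg w\le2\pi$ lies in a sector of opening less than $\pi$ which overlaps this one. The basis solution for $\nu=1$ in that sector has the smallest exponent on the overlap, so it is a multiple of $y_0$. Hence
\begin{equation}\label{y0}
y_0\text{ has exponent }\cos(\arg w)\quad\text{for }0\le\arg w\le2\pi .
\end{equation}
Similarly there is a linear form $y^*$ on the solution space such that, on each ray with $|\arg w|<\pi/N$, a solution $y$ has the largest exponent if and only if $y^*(y)\ne0$.

Let $\varpi=e^{2\pi i/M}$. By (c), $(\mathcal Sy)(z)=\operatorname{diag}(\varpi^{k_i})\,y(z/\varpi)$ maps solutions to solutions, and it shifts $\arg w$ by $2\pi/N$. So $y_j=\mathcal S^jy_0$ has the smallest exponent in the sector $|\arg w-\pi-2\pi j/N|<\pi/N$. Since $\mathcal S$ acts diagonally on the values at $z=0$, there are constants $\gamma_i$ with
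\begin{equation}\label{cj}
c_j:=y^*(y_j)=\sum_i\gamma_i\varpi^{jk_i}.
\end{equation}
By \eqref{y0}, for $-N<j\le0$ the exponent of $y_j$ on the ray $\arg w=0$ is $\cos(2\pi j/N)$. Therefore
\begin{equation}\label{zeros}
c_0\ne0,\qquad c_{-1}=\dots=c_{-(N-1)}=0 .
\end{equation}
Using $\mathcal S$, we may assume that the second ray has $\arg w=\theta_0$ with $|\theta_0|<\pi/N$. The first ray has $\arg w=\theta_0+\chi$ with $\pi\le\chi\le2\pi h-\pi$. It thus lies in the sector of $y_j$ for some $j$ with $0\le j\le m$. It remains to show that $c_j\ne0$ for $0\le j\le m$.

\medskip\noindent\textbf{Step 2:} Nonvanishing for $\S^4$.

The bilinear product of two solutions is constant, and it is preserved by $\mathcal S$. On the ray $\arg w=0$ the solution $y_{-2}$ has exponent $-1$, so it is orthogonal to $\ker y^*$. We may therefore take $y^*=\langle y_{-2},\cdot\rangle$. Then $c_{J-2}=\langle y_0,\mathcal S^Jy_0\rangle$ is even in $J$, and by \eqref{zeros} it vanishes for $J=0,1$. With $\psi=\pi/M$, \eqref{cj} now gives
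\[
c_{J-2}=\gamma\left(\frac{\sin^2J\psi}{\sin^2\psi}-\frac{\sin^2Jl\psi}{\sin^2l\psi}\right),
\]
and $\gamma\ne0$ because $c_0\ne0$. So it suffices to prove
\begin{equation}\label{trig}
|\sin Jl\psi|\sin\psi<\sin J\psi\,\sin l\psi\qquad\text{for }2\le J,l\le M-2 .
\end{equation}
Both sides are unchanged under $J\mapsto M-J$ and under $l\mapsto M-l$, so let $J,l\le M/2$. The function $\sin Jx/\sin x=\sum_{a=0}^{J-1}\cos((J-1-2a)x)$ is nonnegative and strictly decreasing on $(0,\pi/J]$. This proves \eqref{trig} if $Jl\le M$. If $Jl>M$, the right side of \eqref{trig} is at least $4Jl/M^2>4/M>\sin\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faithful} for $\S^4$]
The holonomy is holomorphic in $\lambda$ and $\pi_1(\Sigma)$ is countable. So it suffices to find, for each nontrivial free homotopy class, one $\zeta$ for which $\nabla^\zeta$ has nontrivial holonomy along it.

Take a shortest loop in the class for the flat cone metric $|Q|^{2/N}$. It is a closed chain of straight edges, without zeros of $Q$ in their interiors, and both angles at each vertex are at least $\pi$. If it meets no zero, we declare one of its points to be a vertex. At each vertex fix the coordinate and frame of the normal form.

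Along an edge with unit tangent $\dot\gamma$, the eigenvalues of $\Phi(\dot\gamma)$ are constant and simple. Choose $\beta$ so that on every edge the eigenvalues of $e^{i\beta}\Phi(\dot\gamma)$ have distinct real parts. Let $\zeta^{-1}=-\kappa e^{i\beta}$ with $\kappa\to+\infty$. Parallel sections satisfy
\begin{equation}\label{parallel}
\nabla y=\kappa e^{i\beta}\Phi y+\zeta\Phi^*y .
\end{equation}

\medskip\noindent\textbf{Step 1:} Blow-up at a vertex.

Put $\epsilon=\kappa^{-1/h}$, $z=\epsilon\hat z$ and $y=\epsilon^\Theta\hat y$. By (b), the first term on the right of \eqref{parallel} becomes $e^{i\beta}\Phi(\hat z)\hat y\,d\hat z$. The connection form of $\nabla$ is diagonal and bounded, so it becomes $O(\epsilon)$. The entry $(j,i)$ of $\Phi^*$ is $O(|z|^{m_{ij}})$, so for bounded $\hat z$ the corresponding entry of $\zeta\Phi^*$ becomes
\[
O(\epsilon^{h+1+m_{ij}+\Theta_i-\Theta_j})=O(\epsilon^2).
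\]
Hence the rescaled equation converges locally uniformly to \eqref{model}.

\medskip\noindent\textbf{Step 2:} Transport along an edge.

Consider an edge of length $d_0$, and let $x\in[0,\kappa d_0]$ be $\kappa$ times arc length. On the open edge choose a frame of eigenvectors of $\Phi(\dot\gamma)$, independent of $\kappa$, which near each end is $z^\Theta$ applied to a constant eigenbasis of $\Phi(1)$. In this frame \eqref{parallel} reads
\[
\frac{d\tilde y}{dx}=\Big(\Delta_0+O\big(1/\min\{x,\kappa d_0-x\}\big)\Big)\tilde y,\qquad1\le x\le\kappa d_0-1,
\]
with $\Delta_0$ constant and diagonal. Indeed, away from the ends the error is $O(1/\kappa)$. At distance $\varrho=|z|^h/h$ from an end, $\nabla$ and the derivative of the frame contribute $O(1/(\kappa\varrho))$, and $\zeta\Phi^*$ contributes $O(\kappa^{-2}|z|^{2-2h})=O(1/(\kappa\varrho)^2)$.

Let $a>a'$ be the two largest real parts of the entries of $\Delta_0$, and write $\tilde y=(y_1,y_\perp)$, where $y_1$ corresponds to $a$. Fix $x_0$, independent of $\kappa$, so that the error has norm at most $\delta=(a-a')/10$ on $I=[x_0,\kappa d_0-x_0]$. On $I$ we have
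\[
|y_1|'\ge a|y_1|-\delta(|y_1|+|y_\perp|),\qquad|y_\perp|'\le a'|y_\perp|+\delta(|y_1|+|y_\perp|).
\]
Let $\mathcal L_\kappa$ be the line of solutions with $y_\perp(x_0)=0$. These satisfy $|y_\perp|\le|y_1|$ on $I$, and $|y_1|$ grows at an exponential rate at least $a-2\delta$. Let $\mathcal H_\kappa$ be the hyperplane of solutions with $y_1(\kappa d_0-x_0)=0$. These satisfy $|y_1|\le|y_\perp|$ on $I$, and $|y_\perp|$ grows at a rate at most $a'+2\delta$. The two spaces are uniformly transversal at $x_0$.

Express the transport along the whole edge in the rescaled frames of Step 1, and divide it by its norm. By Step 1, the transports over the two end pieces outside $I$ converge to invertible maps. So, along a subsequence, the normalized transport converges to an operator of rank one. Its kernel is the limit of $\mathcal H_\kappa$ at the initial vertex, and its image is the limit of $\mathcal L_\kappa$ at the final vertex.

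Identify solutions of \eqref{model} with their values at $0$. The growth bounds pass to the limit. Elements of the kernel have exponent at most $a'+2\delta<a$ along the outgoing ray, so they do not have the largest exponent. Elements of the image have exponent at most $-a+2\delta<-a'$ along the ray pointing back into the edge, so they have the smallest exponent there.

\medskip\noindent\textbf{Step 3:} Conclusion.

By Lemma \ref{lem:stokes}, the image of the limit operator of each edge is not contained in the kernel of the next. Hence, along a subsequence, a scalar multiple of the holonomy in the rescaled frame converges to an operator of rank exactly one. The holonomy is therefore not the identity for some $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $\S^4$ and $\S^3$]
By Theorems \ref{thm:neck} and \ref{thm:faithful}, $\Sigma$ contains no homotopically nontrivial embedded annulus of modulus $M_0$ or more, where $M_0$ depends only on $g$ and $\Lambda$. For $g=1$ this bounds the conformal class directly. For $g\ge2$ the collar lemma bounds the hyperbolic systole from below, and Mumford's compactness theorem \cite{Mu} applies.

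For a surface in $\S^3\subset\S^4$, $Q$ is the square of the Hopf differential of the second fundamental form. If it vanishes identically, the immersion covers a great sphere, so $g=0$.
\end{proof}

\section{The affine Toda system for $\CP^2$}\label{sec:cp2}

Let $f:\Sigma\to\CP^2$ be a conformal minimal immersion. Holomorphic and antiholomorphic maps count as superminimal. Otherwise let $V_1,V_2\subset V_0^\perp$ be the line bundles spanned by the $\partial$- and $\bar\partial$-derivatives of $f$, extended across their zeros. They are orthogonal because $f$ is conformal, and \eqref{cyclic} holds on $\Sigma\times\C^3=V_0\oplus V_1\oplus V_2$ with $N=3$, see \cite{EW,BPW}. The cubic differential $Q$ is the product of the three components of $\Phi$.

\begin{proof}[Proof of Theorems \ref{thm:faithful} and \ref{thm:main} for $\CP^2$]
Let $Q=z^mdz^3$ near a point. In suitable holomorphic frames the three components of $\Phi$ are powers of $z$ with product $z^m$, and (a)--(c) hold. Since $f$ is an immersion, one of the two components entering or leaving $V_0$ does not vanish at the point. After a cyclic relabelling we thus have $(k_i)=(0,1,l)$ with $2\le l\le M-1$.

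The only part of Section \ref{sec:main} which must be replaced is Step 2 of Lemma \ref{lem:stokes}. By \eqref{cj} and \eqref{zeros}, $c_{J-2}$ is a nontrivial linear combination of $1$, $\varpi^J$ and $\varpi^{lJ}$ which vanishes for $J=0,1$. Suppose that it also vanishes for some $J$ with $2\le J\le m+2=M-1$. Then the vectors
\[
(1,1,1),\qquad(1,\varpi,\varpi^l),\qquad(1,\varpi^J,\varpi^{lJ})
\]
are linearly dependent. So a complex affine map sends the three distinct points $1,\varpi,\varpi^l$ to $1,\varpi^J,\varpi^{lJ}$. It is not constant, since $\varpi^J\ne1$. It therefore preserves the unit circle, and as it fixes $1$ it is the identity. This gives $\varpi^J=\varpi$, a contradiction. Hence Lemma \ref{lem:stokes} holds, and both theorems follow as before.

For a minimal Lagrangian immersion, $Q$ is a multiple of the $(3,0)$-part of the cubic form, which determines the second fundamental form. If $Q\equiv0$, the immersion covers a totally geodesic $\mathbb{RP}^2$, so $g=0$. Finally, a minimal Legendrian immersion into $\S^5$ projects to a minimal Lagrangian immersion into $\CP^2$ with the same induced metric.
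\end{proof}

\section{Appendix}

We state three classical results used above. The structure $\R_{\rm an}$ is the real field together with the restrictions of real analytic functions to compact boxes, and $\R_{\rm an,exp}$ also contains the exponential function.

\begin{thm}[\cite{DMM,DM}]\label{thm:omin}
Every subset of $\R$ definable in $\R_{\rm an,exp}$ is a finite union of points and intervals. A set $Z$ definable in $\R_{\rm an}$ is subanalytic, and for each $z\in\overline Z$ there is a real analytic curve $\gamma$ with $\gamma(0)=z$ and $\gamma(\sigma)\in Z$ for small $\sigma>0$.
\end{thm}

\begin{thm}[\cite{JK}]\label{thm:JK}
For a compact target there is $r_0>0$ with the following property. Let two continuous maps from a compact connected surface with nonempty boundary take values in the same ball of radius $r_0$ and be harmonic in the interior. If they agree on the boundary, they coincide.
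\end{thm}

\begin{thm}[{\cite[\S12]{Wa}}]\label{thm:wasow}
Let $C_0,C_1$ be constant matrices, and let $C_0$ have simple eigenvalues $\nu$ with eigenvectors $u_\nu$. In every sector of opening less than $\pi$, the equation $dy/dw=(C_0+C_1/w)y$ has a basis of solutions of the form $e^{\nu w}w^{c_\nu}(u_\nu+o(1))$ as $w\to\infty$, with constants $c_\nu$.
\end{thm}

\end{document}
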